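\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent Proof. \quad}
\newcommand{\done}{\hfill $\square$\medskip}

\begin{document}
\title{The threefold way for Wishart and Dyson $\beta$-ensembles built from independent random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The Wishart $\beta$-ensemble, Dyson Brownian motion and the Airy$_\beta$ line ensemble are defined for every $\beta>0$. For $\beta=1,2,4$ they describe how the eigenvalues of a random matrix respond when independent data are added or resampled. We prove that no other value of $\beta$ admits such a description, whatever is put in place of the matrix. Take any sequence of measurable functions of independent random variables, and resample the variables at arbitrary rates. If the two-time laws converge to those of the top four lines of the Airy$_\beta$ line ensemble, then $\beta\in\{1,2,4\}$. The same holds for any four consecutive particles of Dyson Brownian motion in a convex potential, uniformly in the number of particles. No linearity, symmetry, smoothness or notion of eigenvector is assumed. We also determine all models of independent data for the rank one recurrence defining the Wishart $\beta$-ensemble. Each is given by sums of rank one elements in a simple Euclidean Jordan algebra, which we reconstruct from the eigenvalue statistics.
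\end{abstract}

\section{Introduction}
\subsection{Background}
Consider a Wishart matrix of size $r$, formed from standard Gaussian samples with real ($\beta=1$), complex ($\beta=2$) or real quaternion ($\beta=4$) entries. Its eigenvalues $\lambda$ can be updated without knowledge of the eigenvectors. Given the samples so far, one further sample replaces $\lambda$, in law, by the eigenvalues of
\begin{equation}\label{rec}
{\rm diag}(\lambda)+\vec x\,\vec x^{\,T},\qquad q_i:=x_i^2\ \text{ independent with law }\Gamma[\beta/2,2].
\end{equation}
Here $\Gamma[s,\sigma]$ is the gamma distribution with shape $s$ and scale $\sigma$. Building on \cite{FR05}, Forrester \cite{Fo13} showed that for every $\beta>0$ this recurrence, with a variance parameter inserted at each step, generates the spiked and general variance Wishart $\beta$-ensembles. A similar construction was given in \cite{DEKV13}. It was motivated there by Edelman's method of ghosts and shadows \cite{Ed10}, which proposes that for each $\beta$ some $\beta$-dimensional substitute for the Gaussian entries lies behind the eigenvalues.

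The continuous counterpart of (\ref{rec}) is Dyson Brownian motion \cite{Dy62a},
\begin{equation}\label{dbm}
d\lambda_i=dB_i+\frac\beta2\sum_{j\ne i}\frac{dt}{\lambda_i-\lambda_j}-\frac12U'(\lambda_i)\,dt,\qquad i=1,\dots,N.
\end{equation}
For quadratic $U$ and every $\beta>0$, the largest particles of the stationary process converge, after centring and Brownian scaling, to the Airy$_\beta$ line ensemble \cite{GXZ24,HZ24}. At a fixed time this is the spectrum of the stochastic Airy operator \cite{RRV11}, which is almost surely simple.

For $\beta=1,2,4$, both (\ref{rec}) and (\ref{dbm}) describe the response of a system to a change in its independent ingredients. Dyson's threefold way \cite{Dy62b} explains why these values occur, on the assumption that the system is a linear operator with a symmetry group. Can other values occur once that assumption is dropped?

At a single time they can, because the tridiagonal models of \cite{DE02} and their spiked versions \cite{BV13} have independent entries for all $\beta$. Beyond a single time the picture has been unclear. The diffusive matrix models of \cite{AG13,HIM23} realise (\ref{dbm}) for other values of $\beta$, but their noise depends on the current eigenvectors. Matrices over Clifford algebras and the octonions are examined in \cite{BZ14,Li16}, and the dynamics of the tridiagonal model in \cite{EJN24}. The lack of a general $\beta$ matrix white noise is noted in \cite{BV16}, and \cite{Lu21} asks for a general $\beta$ analogue of the matrix valued free field. We know of no earlier result that excludes nonlinear models, or models which become exact only in a scaling limit.

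\subsection{A resampling viewpoint and outline}
Fix $r\ge2$, and let $C=\{y\in\R^r:y_1\ge\dots\ge y_r,\ \sum y_i=0\}$. A \emph{resampling model} consists of finitely many independent random variables $\xi=(\xi_i)$ with values in arbitrary measurable spaces, rates $c_i\ge0$, and a measurable function $F(\xi)\in C$. We form $\xi^t$ by replacing each $\xi_i$, independently with probability $1-e^{-c_it}$, by an independent copy. This is the usual setting of noise sensitivity \cite{BKS99}. The function $F$ could record eigenvalues of a random matrix or graph, energy levels of a disordered system, or passage times in a percolation model.

Let $(\mu_t)$ be probability measures on $C\times C$, indexed by rational $t\ge0$. We call $(\mu_t)$ a \emph{resampling limit} if along some sequence of resampling models the law of $(F(\xi),F(\xi^t))$ converges weakly to $\mu_t$ for each $t$.

Next let $U:\R\to\R$ be convex with $e^{-U}$ integrable, and let $\pi$ be the probability measure on $\lambda_1>\dots>\lambda_N$ with density proportional to
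$$
\prod_{i=1}^Ne^{-U(\lambda_i)}\prod_{i<j}(\lambda_i-\lambda_j)^\beta .
$$
By (\ref{dbm}) we mean the stationary process whose Dirichlet form is the closure of $\frac12\int|\nabla u|^2d\pi$ on $C_c^\infty(\R^N)$; for collisions when $\beta<1$ see \cite{CL97}. An \emph{$r$-cluster} is the $C$-valued process $y(t)$ obtained from $r$ consecutive particles by subtracting their mean. This class of processes is invariant under Brownian scaling. We call $(\mu_t)$ a \emph{Dyson limit} if it is the weak limit of the laws of $(y(0),y(t))$ along a sequence of $r$-clusters with fixed $\beta$, and its one-time marginal is not $\delta_0$. The number $N$, the potential and the position of the cluster may all vary along the sequence. Finite systems, the soft edge and the bulk are thus all included.

Set
\begin{equation}\label{list}
\cB_2=\{1,2,3,\dots\},\qquad\cB_3=\{1,2,4,8\},\qquad\cB_r=\{1,2,4\}\quad(r\ge4).
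\end{equation}
Our main result, Theorem \ref{main}, is that \emph{a Dyson limit can be a resampling limit only if $\beta\in\cB_r$}. In particular, the Airy$_\beta$ line ensemble is a limit of functions of independent random variables under resampling if and only if $\beta=1,2$ or $4$ (Theorem \ref{airy}). For the recurrence (\ref{rec}) we obtain more. It comes from independent data if and only if $\beta\in\cB_r$, and the data can then always be converted into rank one matrices (Theorem \ref{wish}). So ghost samples, understood as random objects of any kind, do not exist for the remaining values of $\beta$.

Section 2 shows that a polynomial realisation of the generator of (\ref{dbm}) carries a Jordan algebra structure, and that an approximate realisation in Wiener chaos yields an exact one. Section 3 applies this to (\ref{rec}). In Section 4 we use log-concavity to isolate an $r$-fold collision inside an arbitrary Dyson limit. In Section 5 we magnify a resampling model at such a collision and pass to Wiener chaos.

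That the repulsion exponent should be read off at a degeneracy goes back to von Neumann and Wigner \cite{NW29}. The list (\ref{list}) is that of Jordan, von Neumann and Wigner \cite{JNW34}, and it is familiar too from isoparametric geometry \cite{Ca39,Th91}. The task here is to produce the algebra from measurable functions and approximate two-time laws.

\section{Polynomial realisations of the Dyson operator}
\subsection{Recovering a Jordan algebra}
Let $\cS$ be the algebra of real symmetric polynomials in $\lambda_1,\dots,\lambda_r$, with power sums $p_k$ (where $p_0=r$) and elementary polynomials $e_k$. Put
$$
D=\sum_i\partial_i^2+\beta\sum_{i\ne j}\frac{\partial_i}{\lambda_i-\lambda_j},\qquad d=\tfrac12Dp_2=r+\tfrac12\beta r(r-1).
$$
The operator $D$ acts on $\cS$ and lowers degrees by two. If $d$ is an integer, a \emph{polynomial realisation} is a unital algebra homomorphism $P:\cS\to\R[x_1,\dots,x_d]$ which respects the grading by degree and satisfies
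$$
Pp_2=|x|^2,\qquad\nabla^2P=PD .
$$

We recall some facts from \cite[Ch.~II--V]{FK94}. A Euclidean Jordan algebra $V$ is a finite dimensional commutative real algebra with a unit $I$ and an inner product, whose multiplication operators $L(x)y=x\circ y$ are symmetric and satisfy $[L(x),L(x^2)]=0$. It is power associative. Each element can be written as $\sum t_ic_i$ for a Jordan frame $c_1,\dots,c_s$, that is, a system of orthogonal primitive idempotents with sum $I$. The $t_i$ are its eigenvalues and $s$ is the rank of $V$. A frame gives the Peirce decomposition $V=\bigoplus\R c_i\oplus\bigoplus_{i<j}V_{ij}$, where $L(c_i)=L(c_j)=\frac12$ on $V_{ij}$. The algebra is simple when all $V_{ij}$ are nonzero. They then have a common dimension, the Peirce constant. A simple algebra of rank $r$ and Peirce constant $\beta$ exists precisely when $\beta\in\cB_r$ \cite{JNW34}.

\begin{proposition}\label{jordan}
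Suppose a polynomial realisation exists. Then $\R^d$ is a simple Euclidean Jordan algebra of rank $r$ and Peirce constant $\beta$, with inner product $\tr(x\circ y)$, and $Pf(x)$ is the value of $f$ at the eigenvalues of $x$. In particular $\beta\in\cB_r$.
\end{proposition}

\pf Write $P_k=Pp_k$ and $X_k=\nabla P_{k+1}/(k+1)$, and let $H_k$ be the Jacobian matrix of $X_k$, which is symmetric. Since $2\nabla f\cdot\nabla g=D(fg)-fDg-gDf$, and likewise for $\nabla^2$, we have $\langle X_k,X_l\rangle=P_{k+l}$. Differentiation gives
\begin{equation}\label{HX}
H_kX_l+H_lX_k=(k+l)X_{k+l-1}.
\end{equation}
Pair this with $X_m$ and permute $k,l,m$. Solving the three resulting linear equations gives
\begin{equation}\label{XHX}
\langle X_m,H_kX_l\rangle=kP_{k+l+m-1}.
\end{equation}

Now $X_0$ is a constant vector $I$, and $X_1=x$. Define a commutative product by $x\circ x=X_2$. The form $\langle x\circ y,z\rangle$ is the polarisation of $P_3$, so each $L(x)$ is symmetric, and $H_2=2L(x)$. Put
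$$
x^3=x\circ x^2,\qquad a=x^2\circ x^2,\qquad b=x\circ x^3,\qquad c=\langle x^2\circ x^3,x^3\rangle .
$$
Equation (\ref{HX}) with $(k,l)=(2,0),(2,2),(2,3)$ shows in turn that $I$ is a unit, that $X_3=x^3$, and that $5X_4=a+4b$. Hence
$$
H_3y=x^2\circ y+2x\circ(x\circ y),\qquad5H_4y=4x^2\circ(x\circ y)+4x^3\circ y+4x\circ H_3y .
$$
Equation (\ref{XHX}) with $(k,l,m)=(2,3,4),(3,3,3),(4,3,2)$ then gives
$$
\langle b,X_4\rangle=\tfrac15\big(\langle a,b\rangle+4|b|^2\big)=P_8,\qquad c+2|b|^2=3P_8,\qquad\langle a,b\rangle+c=2P_8 .
$$
These imply $|b|^2=P_8$. As also $|X_4|^2=P_8$, we get $|b-X_4|^2=0$, and so $a=b$. (This step is an algebraic form of O'Neill's curvature formula for a submersion between flat spaces.) Differentiating the identity $a=b$ gives
$$
4L(x^2)L(x)=L(x^3)+L(x)L(x^2)+2L(x)^3 .
$$
Subtracting the transpose leaves $5[L(x^2),L(x)]=0$, so we have a Euclidean Jordan algebra. By power associativity and (\ref{HX}) with $l=2$, induction shows that $X_k=x^k$. Thus $P_k=\langle I,x^k\rangle$ for all $k\ge0$.

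Take a Jordan frame and $x=\sum_{i=1}^st_ic_i$ with distinct $t_i$. Then $P_k(x)=\sum m_it_i^k$, where $m_i=|c_i|^2>0$. The homomorphism $f\mapsto Pf(x)$ is evaluation at some multiset of $r$ complex numbers. By comparing power sums, this multiset consists of the $t_i$ with multiplicities $m_i$. In particular the $m_i$ are positive integers.

For a polynomial $\varphi$ write $\varphi[t,t']=(\varphi(t)-\varphi(t'))/(t-t')$. By induction on the degree, the Jacobian of $x\mapsto\varphi(x)$ acts as $\varphi'(t_i)$ on $c_i$ and as $\varphi[t_i,t_j]$ on $V_{ij}$. Put $d_{ij}=\dim V_{ij}$. The relations $\nabla^2P_k=P(Dp_k)$ then say that for every $\varphi$,
$$
\sum_i\varphi'(t_i)+\sum_{i<j}d_{ij}\varphi[t_i,t_j]
=\sum_i\Big(m_i+\beta\binom{m_i}2\Big)\varphi'(t_i)+\beta\sum_{i<j}m_im_j\varphi[t_i,t_j].
$$
The values $\varphi(t_i)$ and $\varphi'(t_i)$ can be prescribed freely. The coefficient of $\varphi'(t_i)$ gives $m_i=1$, so $s=r$. The coefficient of $\varphi(t_i)$ gives $\sum_{j\ne i}(d_{ij}-\beta)/(t_i-t_j)=0$. Letting $t_j\to t_i$ we conclude that $d_{ij}=\beta>0$, and the assertions follow. \done

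\subsection{Reduction from Wiener chaos}
For $f\in\cS$ define $h_f(\lambda,t)=e^{-tD/2}f(\lambda)$ and $h_f=h_f(\cdot,1)$. The map $f\mapsto h_f$ is a linear bijection of $\cS$. If $f$ is homogeneous of degree $k$ then $(D-\lambda\cdot\nabla)h_f=-kh_f$.

On a Gaussian space with coordinates $\gamma=(\gamma_i)$, the operator $\mathcal L=\nabla^2-\gamma\cdot\nabla$ acts as $-k$ on the $k$th Wiener chaos. On a sum of chaoses of bounded order all $L^p$ norms with $p<\infty$ are equivalent, with constants independent of the dimension \cite{Ja97}. The treatment of the second chaos below is close to that in \cite{NP09}.

\begin{proposition}\label{chaos}
Let $\Phi_n$ be linear maps from $\cS$ to $L^2$ of Gaussian spaces, with $\Phi_n1=1$. Suppose that

\smallskip\noindent
{\rm(i)} $\Phi_nh_f$ lies in the $k$th chaos when $f$ is homogeneous of degree $k$;

\noindent
{\rm(ii)} for all $f,g\in\cS$, the norms $\|\Phi_nf\|_2$ are bounded and $\Phi_n(fg)-\Phi_nf\,\Phi_ng\to0$ in probability.

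\smallskip\noindent
Then $d$ is an integer and a polynomial realisation $P$ exists. If $\Phi_n=\Phi$ does not depend on $n$, then $\Phi f=Pf(x)$ for a standard Gaussian vector $x\in\R^d$ with components in the first chaos.
\end{proposition}

\pf Write $\approx$ when a difference tends to zero in $L^2$. By equivalence of norms, $\Phi_n(fg)\approx\Phi_nf\,\Phi_ng$. By (i),
\begin{equation}\label{int}
\mathcal L\Phi_n=\Phi_n(D-\lambda\cdot\nabla).
\end{equation}
Since $2\nabla F\cdot\nabla G=\mathcal L(FG)-F\mathcal LG-G\mathcal LF$, and $\mathcal L$ is bounded on chaoses of bounded order, it follows that
\begin{equation}\label{gam}
\nabla\Phi_nf\cdot\nabla\Phi_ng\approx\Phi_n(\nabla f\cdot\nabla g).
\end{equation}

As $h_{p_2}=p_2-d$, we can write $\Phi_np_2=d+\sum B_{ij}(\gamma_i\gamma_j-\delta_{ij})$ with $B=B_n$ symmetric and Hilbert--Schmidt. For $f=g=p_2$, (\ref{gam}) reads $|B\gamma|^2\approx\Phi_np_2$. Thus $\tr B^2\to d$ and $\|B^2-B\|_{\rm HS}\to0$. Let $\Pi$ be the spectral projection of $B$ for $(\frac12,\infty)$. Then $\|B-\Pi\|_{\rm HS}\le2\|B^2-B\|_{\rm HS}$, so the rank of $\Pi$ tends to $d$. Therefore $d$ is an integer, and equals this rank for large $n$. Choose coordinates $\gamma=(x,\gamma')$ in which $\Pi$ is the projection onto $x\in\R^d$. We have $\Phi_np_2\approx|x|^2$.

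Let $f$ be homogeneous of degree $k$. Then $\nabla f\cdot\nabla p_2=2kf$, and (\ref{gam}) gives
$$
x\cdot\nabla_x\Phi_nf\approx k\,\Phi_nf .
$$
Expand $\Phi_nf=\sum_{|\alpha|\le k}x^\alpha c_\alpha(\gamma')$, where $c_\alpha$ has chaos order at most $k-|\alpha|$. The $L^2$ norm of such a sum is comparable to $\sum\|c_\alpha\|_2$. Hence $c_\alpha\approx0$ for $|\alpha|<k$, while for $|\alpha|=k$ the $c_\alpha$ are bounded constants. Along a diagonal subsequence we therefore have $\Phi_nf\approx Pf(x)$ for all $f$, where $P$ respects the grading. The map $P$ is multiplicative and satisfies (\ref{int}). By homogeneity this means $\nabla^2P=PD$. If $\Phi_n$ does not depend on $n$, each $\approx$ above is an equality. \done

\section{Data models for the Wishart $\beta$-ensemble}
A \emph{data model} for (\ref{rec}) consists of independent, identically distributed $\xi_1,\xi_2,\dots$ in any measurable space, together with measurable functions $\Lambda_N=\Lambda_N(\xi_1,\dots,\xi_N)\in\R^r$. We require $\Lambda_0=0$, and that $\Lambda_N$ be symmetric in its arguments. We also require that, given $\xi_1,\dots,\xi_N$, the vector $\Lambda_{N+1}$ has the law of the ordered eigenvalues of (\ref{rec}) with $\lambda=\Lambda_N$. These are the properties enjoyed by the spectrum of a classical Wishart matrix as a function of its samples.

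We will use the fact \cite{FK94} that in a simple Euclidean Jordan algebra, if $Y$ has rank at most one, then
\begin{equation}\label{det}
\det(x+Y)=\det(x)\,\big(1+\langle x^{-1},Y\rangle\big).
\end{equation}
We write $e_k(x)$ for $e_k$ evaluated at the eigenvalues of $x$, and $\partial_Y$ for the derivative in the direction $Y$.

\begin{theorem}\label{wish}
A data model exists if and only if $\beta\in\cB_r$. For any data model there is a simple Euclidean Jordan algebra of rank $r$ and Peirce constant $\beta$, and a measurable map $Y$ into its positive elements of rank at most one, such that almost surely $\Lambda_N$ is the spectrum of $Y(\xi_1)+\dots+Y(\xi_N)$ for every $N$.
\end{theorem}

\pf Suppose first that $\beta\in\cB_r$. In the corresponding algebra there is a random rank one element $Y$ with $\E e^{-\langle x,Y\rangle}=\det(I+2x)^{-\beta/2}$ \cite[Ch.~VII]{FK94}. In every Jordan frame the $q_i=\langle c_i,Y\rangle$ are independent with law $\Gamma[\beta/2,2]$. By (\ref{det}), the characteristic polynomial of $\sum\lambda_ic_i+Y$ is
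$$
\prod_i(z-\lambda_i)\Big(1-\sum_i\frac{q_i}{z-\lambda_i}\Big),
$$
which is that of (\ref{rec}). So independent copies of $Y$ form a data model.

Conversely, take any data model and put $\nu_N=(\Lambda_N-\beta N(1,\dots,1))/\sqrt{2\beta}$. One step replaces $\nu$ by the spectrum of ${\rm diag}(\nu)+Z$, where $Z=(\vec x\,\vec x^{\,T}-\beta\,{\rm Id})/\sqrt{2\beta}$. We may give the $x_i$ independent random signs. The entries $Z_{ij}$, $i\le j$, are then centred and uncorrelated, with $\E Z_{ii}^2=1$ and $\E Z_{ij}^2=\beta/2$ for $i<j$. Any $f\in\cS$ is a polynomial in the matrix entries. By Taylor expansion and second order perturbation theory, the transition operator $K$ acts on $\cS$ as
\begin{equation}\label{K}
K=\exp(\tfrac12D+R),\qquad R\text{ lowering degrees by at least three}.
\end{equation}

Let $f$ be homogeneous of degree $k$. Then $M^f_N=(K^{-N}f)(\nu_N)$ is a martingale for the filtration of the $\xi_i$, and is symmetric in them. Its Hoeffding decomposition is therefore
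$$
M^f_N=\sum_{S\subset\{1,\dots,N\}}\kappa_{f,|S|}(\xi_S),
$$
with completely degenerate symmetric kernels that do not depend on $N$. By (\ref{K}),
$$
\sum_j\binom Nj\|\kappa_{f,j}\|_2^2=\E(M_N^f)^2=\big(K^N(K^{-N}f)^2\big)(0)=O(N^k),
$$
so $\kappa_{f,j}=0$ for $j>k$. By the limit theorem for degenerate $U$-statistics \cite{DM83}, the variables $N^{-k/2}M^f_N$ converge jointly in law to $W_k(\kappa_{f,k})/k!$. Here $W_k$ is the multiple Wiener integral over the centred square integrable functions of $\xi_1$.

Since $\E|\nu_N|^2=dN$, (\ref{K}) also gives $N^{-k/2}M_N^f-h_f(\nu_N/\sqrt N)\to0$ in probability. Define $\Phi$ linearly by $\Phi h_f=W_k(\kappa_{f,k})/k!$. Then $g(\nu_N/\sqrt N)\to\Phi g$ in law, jointly over $g\in\cS$, and so $\Phi$ is multiplicative. Propositions \ref{chaos} and \ref{jordan} now provide the Jordan algebra $V=\R^d$, and show that $\beta\in\cB_r$.

They also give $\Phi f=Pf(W_1(y))$, where $y(\xi)\in V$ is centred with identity covariance. Comparing components in the $k$th chaos,
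\begin{equation}\label{top}
\kappa_{f,k}(\xi_1,\dots,\xi_k)=\partial_{y(\xi_1)}\cdots\partial_{y(\xi_k)}Pf .
\end{equation}
Put $Y=\beta I+\sqrt{2\beta}\,y$ and $Y_i=Y(\xi_i)$. We claim that for $0\le k\le r$,
\begin{equation}\label{mixed}
e_k(\Lambda_k)=\partial_{Y_1}\cdots\partial_{Y_k}e_k .
\end{equation}
Both sides are symmetric in $\xi_1,\dots,\xi_k$, and by (\ref{top}) they have the same Hoeffding component of order $k$. Averaging either side over $\xi_k$ gives $\beta(r-k+1)$ times the same side for $k-1$. On the left this follows from (\ref{rec}), because $\Lambda_{k-1}$ has at most $k-1$ nonzero entries. On the right it follows from $\E Y=\beta I$. The claim follows by induction.

The left side of (\ref{mixed}) is non-negative. By continuity the right side is non-negative whenever all $Y_i$ lie in the support of the law of $Y$. Taking them equal shows that $e_k(Y)\ge0$ for all $k$, so $Y$ has non-negative eigenvalues. Moreover
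$$
2\E e_2(Y)=\E(\tr Y)^2-\E|Y|^2=(\beta^2r^2+2\beta r)-(\beta^2r+2\beta d)=0 .
$$
Hence $Y$ has rank at most one.

Finally, for a finite set $S$ of indices evaluate $\Lambda$, $\nu$ and $M^f$ on the data $\xi_S$. Then $M^f(S)$ is a polynomial of degree at most $\deg f$ in the indicators $1_{i\in S}$. By (\ref{K}), $f(\nu(S))$ is a sum of terms $|S|^aM^{g}(S)$ with $\deg g\le\deg f-2a$, so it has the same property. Thus $e_k(\Lambda(S))$ has degree at most $k$ in the indicators. It vanishes for $|S|<k$, and so
$$
e_k(\Lambda(S))=\sum_{T\subset S,\,|T|=k}e_k(\Lambda(T)).
$$
By (\ref{det}), $e_k(\sum t_iY_i)$ is affine in each $t_i$. Together with (\ref{mixed}), this shows that the right side equals $e_k(\sum_{i\in S}Y_i)$. \done

\section{Dyson Brownian motion near a multiple collision}
Let $E=\{y\in\R^r:\sum y_i=0\}$, and let $m(dy)=\prod_{i<j}(y_i-y_j)^\beta dy$ on $C$. This measure is homogeneous of degree $d-1$. Throughout, $\langle\cdot,\cdot\rangle_m$ and $\|\cdot\|_m$ refer to $L^2(m)$.

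We use the following results of Dunkl theory \cite{Ro03,RV98}. The operator $A=-\frac12D$ on symmetric functions in $C_c^\infty(E)$ is essentially self-adjoint in $L^2(m)$. The semigroup $Q_t=e^{-tA}$ is conservative and Feller. It is the transition semigroup of $r$ particles obeying (\ref{dbm}) with $U=0$, after their mean is subtracted; the mean is an independent Brownian motion.

\begin{proposition}\label{blow}
For every Dyson limit there is a constant $c>0$ such that, for all $f,g\in C_c(C)$ and rational $t\ge0$,
\begin{equation}\label{bl}
\varepsilon^{1-d}\int f(y/\varepsilon)g(y'/\varepsilon)\,\mu_{\varepsilon^2t}(dy,dy')\to c\,\langle f,Q_tg\rangle_m
\end{equation}
as $\varepsilon\to0$ through rational values.
\end{proposition}

\pf In the $n$th approximating system, let $z$ denote the mean of the cluster together with the remaining particles. The equilibrium measure is $\pi_n=w_n(y,z)\,m(dy)\,dz$. Write each remaining pair interaction as $(\lambda_i-\lambda_j)_+^\beta$ with $i<j$. This extends $w_n$ to all $y\in E$, as a function which is symmetric in $y$ and log-concave in $(y,z)$. The permutations of $y$ have average zero, so
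$$
w_n(y,z)\le w_n(0,z).
$$
By Pr\'ekopa's theorem $\psi_n(y)=\int w_n(y,z)\,dz$ is log-concave. Put $\phi_n=\psi_n/\psi_n(0)\le1$.

We first show that the $\phi_n$ are uniformly continuous at zero. The symmetric group acts irreducibly on $E$. By compactness there is therefore $\kappa>0$ such that the convex hull of the orbit of any unit vector contains the ball of radius $\kappa$. Let $R_n=\sup\{|y|:\phi_n(y)\ge e^{-1}\}$, which is positive and finite. Log-concavity gives
\begin{equation}\label{lc}
\phi_n(y)\ge e^{-2|y|/(\kappa R_n)}\quad(|y|\le\tfrac12\kappa R_n),\qquad\phi_n(y)\le e^{-|y|/(2R_n)}\quad(|y|\ge2R_n).
\end{equation}
Hence $\psi_n(0)R_n^{d-1}$ lies between positive constants, and the density of $y/R_n$ is dominated by a fixed integrable function. Since $y$ converges in law to a limit other than $\delta_0$, the $R_n$ are bounded away from $0$ and $\infty$. Passing to a subsequence, we have for some constant $C_0$
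\begin{equation}\label{lip}
\psi_n(0)\to c\in(0,\infty),\qquad0\le1-\phi_n(y)\le C_0|y| .
\end{equation}

Fix a nonzero $f\in C_c(C)$ and $\alpha>0$, and let $L_n$ be the generator of the $n$th system. Let $\sigma_{n,\varepsilon}$ be the spectral measure of $-\varepsilon^2L_n$ in the vector $f(y/\varepsilon)$, divided by $\psi_n(0)\varepsilon^{d-1}$. By the variational formula for the resolvent,
\begin{equation}\label{var}
\int\frac{\sigma_{n,\varepsilon}(ds)}{\alpha+s}=\frac1{\psi_n(0)\varepsilon^{d-1}}\sup_u\int\Big(2f(y/\varepsilon)u-\alpha u^2-\frac{\varepsilon^2}2|\nabla u|^2\Big)d\pi_n .
\end{equation}
We show that as $\varepsilon\to0$ this tends to $J=\langle f,(\alpha+A)^{-1}f\rangle_m$, uniformly in $n$.

Given a small $\eta>0$, choose a symmetric $g\in C_c^\infty(E)$ with $\|f-(\alpha+A)g\|_m\le\eta$. Let $B$ be a ball containing the supports of $f$ and $g$, and put
$$
q(v)=\int_{B\cap C}\big(\alpha v^2+\tfrac12|\nabla v|^2\big)dm .
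$$
Both $q(g)$ and $\langle f,g\rangle_m$ equal $J+O(\eta)$. Taking $u=g(y/\varepsilon)$ and using (\ref{lip}), we see that (\ref{var}) is at least $J-O(\eta)-O_\eta(\varepsilon)$.

For the upper bound, take $u$ smooth and discard all derivatives except those in $y$. With $v_z(y)=u(\varepsilon y,z)$ and $\omega_z(y)=w_n(\varepsilon y,z)/w_n(0,z)\le1$, the expression maximised in (\ref{var}) is at most the average of
\begin{equation}\label{fib}
\int\big(2fv_z-\alpha v_z^2-\tfrac12|\nabla v_z|^2\big)\,\omega_z\,dm
\end{equation}
over the probability measure $w_n(0,z)\,dz/\psi_n(0)$. For every $z$, (\ref{fib}) is at most $\|f\|_m^2/\alpha$.

By (\ref{lip}), the average of $1-\omega_z(y)$ is at most $C_0\varepsilon|y|$. Apply this at the vertices of a simplex containing $B$, and use the log-concavity of $\omega_z$. It follows that $\omega_z\ge1-\eta$ on $B$, except for a set of $z$ of probability $O_\eta(\varepsilon)$. Outside that set, replace $f$ by $(\alpha+A)g$ and integrate by parts; there are no boundary terms, because the density of $m$ vanishes on the walls. The Cauchy--Schwarz inequality gives
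$$
\int fv_z\omega_z\,dm\le\big(q(g)^{1/2}+O(\eta)\big)\,q(v_z)^{1/2}.
$$
The quadratic part of (\ref{fib}) is at most $-(1-\eta)q(v_z)$. So (\ref{fib}) is at most $J+O(\eta)$, which proves the claimed convergence.

The total mass of $\sigma_{n,\varepsilon}$ also tends to $\|f\|_m^2$ uniformly in $n$. Along any sequence with $\varepsilon\to0$, therefore, $\sigma_{n,\varepsilon}$ converges weakly to the spectral measure of $A$ in $f$. Thus $\int e^{-ts}\sigma_{n,\varepsilon}(ds)\to\langle f,Q_tf\rangle_m$ uniformly in $n$. Letting $n\to\infty$ first gives (\ref{bl}) for $g=f$. The general case follows by polarisation, since $\mu_t$ is symmetric. \done

\section{Resampling limits}
\subsection{Additive families}
Let $\lambda(t)$ denote the process (\ref{dbm}) with $r$ particles, $U=0$ and $\lambda(0)=0$. An \emph{additive family} of size $M$ is a collection of random vectors $\Lambda(u)\in\R^r$, indexed by $u\subset\{1,\dots,M\}$, with the following pair laws. To obtain $(\Lambda(u),\Lambda(v))$, run $\lambda$ for time $|u\cap v|$, and then run two independent continuations for times $|u\setminus v|$ and $|v\setminus u|$. The classical example is the spectrum of $\sum_{i\in u}G_i$, for independent Gaussian matrices $G_i$.

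\begin{proposition}\label{family}
If a resampling limit satisfies (\ref{bl}), then additive families of every size exist.
\end{proposition}

\pf Divide the function $F$ by $\varepsilon$ and multiply the rates by $\varepsilon^2$. By (\ref{bl}) and a diagonal argument, we obtain resampling models $F_n$ and constants $Z_n$ such that
\begin{equation}\label{pair}
Z_n^{-1}\E\,f(F_n(\xi))\,g(F_n(\xi^t))\to\langle f,Q_tg\rangle_m
\end{equation}
for all $f,g\in C_c(C)$ and all integers $t\ge0$. Let $T_t$ be the resampling semigroup, which is self-adjoint. Expanding the square and using (\ref{pair}) at times $2t$, $t$ and $0$ gives
\begin{equation}\label{L2}
Z_n^{-1}\E\big(T_t(f\circ F_n)-g\circ F_n\big)^2\to\|Q_tf-g\|_m^2 .
\end{equation}
Given $f_1,f_2,f_3\in C_c(C)$, approximate each $Q_{t_j}f_j$ in $L^2(m)$ by some $g_j\in C_c(C)$ with $\|g_j\|_\infty\le\|f_j\|_\infty$. Replace the factors below one at a time, using (\ref{L2}) and the $L^2\times L^2\times L^\infty$ H\"older inequality. The result is
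\begin{equation}\label{triple}
Z_n^{-1}\E\prod_{j=1}^3T_{t_j}(f_j\circ F_n)\to\int\prod_{j=1}^3Q_{t_j}f_j\,dm .
\end{equation}

For each coordinate $i$, take independent copies $\xi_i^{(S)}$ of $\xi_i$, one for every $S\subset\{1,\dots,M\}$. Independently, take a random set $S_i$ containing each element independently with probability $1-e^{-c_i}$. Define
$$
\xi_i(u)=\xi_i^{(u\cap S_i)} .
$$
The copies used in $\xi_i(\emptyset)$, $\xi_i(u)$ and $\xi_i(v)$ coincide with the one used in $\xi_i(u\cap v)$ exactly when $S_i$ misses $u\cap v$, $u\setminus v$ and $v\setminus u$ respectively. These three events are independent, and the copies which do not so coincide are distinct from one another. Hence, given $\xi(u\cap v)$, the vectors $\xi(\emptyset),\xi(u),\xi(v)$ are independent resamplings of it, for times $|u\cap v|$, $|u\setminus v|$, $|v\setminus u|$.

Fix $h\in C_c(C)$ with $h\ge0$ and $\int h\,dm=1$. Weight the probability measure by $h(F_n(\xi(\emptyset)))$ and normalise. By (\ref{triple}), the weighted expectation of $f(F_n(\xi(u)))\,g(F_n(\xi(v)))$ tends to
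$$
\int h\;Q_{|u\cap v|}\big(Q_{|u\setminus v|}f\cdot Q_{|v\setminus u|}g\big)\,dm .
$$
This defines a probability measure on $C\times C$, since $Q_t$ is conservative. So the family $(F_n(\xi(u)))_u$ is tight, and has a subsequential limit with these pair laws. Now let $h\,dm\to\delta_0$, use the Feller property, and take a further subsequential limit. Finally restore the mean, by adding $r^{-1/2}\sum_{i\in u}\zeta_i$ to each coordinate of the vector indexed by $u$, where the $\zeta_i$ are independent standard Gaussians. \done

\subsection{Passage to Gaussian variables}
We will hold an additive family fixed and regard it as a function of a random set $u$. Let $u$ contain each index independently with probability $\delta$. Put $\sigma^2=\delta(1-\delta)$, $\chi_i=(1_{i\in u}-\delta)/\sigma$ and $\chi_S=\prod_{i\in S}\chi_i$. A function $G(u)=\sum_S\hat G(S)\chi_S$ has influences
$$
{\rm Inf}_i(G)=\sum_{S\ni i}\hat G(S)^2=\sigma^2\,\E_u\big(G(u\cup\{i\})-G(u\setminus\{i\})\big)^2 .
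$$
We need the invariance principle of \cite{MOO10}, in its vector valued form \cite{Mo10}. Let $G=(G_1,\dots,G_s)$ be multilinear polynomials of degree at most $k$, let $\gamma$ be a standard Gaussian vector, and let $\Psi$ have bounded third derivatives. Then
\begin{equation}\label{inv}
|\E\Psi(G(\chi))-\E\Psi(G(\gamma))|\le C_{k,s,\delta,\Psi}\sum_{a,i}{\rm Inf}_i(G_a)^{3/2}.
\end{equation}
This is the bound given by replacing one variable at a time and applying hypercontractivity.

\begin{proposition}\label{gauss}
If additive families of every size exist, then $\beta\in\cB_r$.
\end{proposition}

\pf Let $f\in\cS$ be homogeneous of degree $k\ge1$. By It\^o's formula $h_f(\lambda(t),t)$ is a martingale with bracket $\int|\nabla h_f|^2dt$. By Brownian scaling its second moment is $C_ft^k$ for some constant $C_f$. Put
$$
G_f(u)=(\delta M)^{-k/2}h_f(\Lambda(u),|u|).
$$
Averaging over the family, the prescribed pair laws give
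$$
\E\,G_f(u)G_f(v)=C_f(\delta M)^{-k}|u\cap v|^k .
$$
Expand $|u\cap v|^k$ as a sum over $k$-tuples of indices. Multiply by $\chi_S(u)\chi_S(v)$ and average over independent $u$ and $v$. A tuple whose set of indices is $T$ contributes $\sigma^{2|S|}\delta^{2(|T|-|S|)}$ if $S\subset T$, and zero otherwise. Thus $G_f$ almost surely has degree at most $k$. As $M\to\infty$ the tuples with distinct entries dominate, and
\begin{equation}\label{lev}
\sum_{|S|=j}\E\,\hat G_f(S)^2\to C_f\binom kj(1-\delta)^j\delta^{k-j}.
\end{equation}

Let $\bar G_f$ be the part of $G_f$ of degree exactly $k$, and put $\bar G_1=1$. By (\ref{lev}), $\limsup_M\E(G_f-\bar G_f)^2\le C_fk\delta$. Also $|u|/(\delta M)\to1$ in probability, and given $u$ the vector $\Lambda(u)$ has the law of $\lambda(|u|)$. Therefore
\begin{equation}\label{law}
(\bar G_f(\chi))_f\to\big(h_f(\lambda(1))\big)_f
\end{equation}
in finite dimensional distributions, as first $M\to\infty$ and then $\delta\to0$. Here the laws include the randomness of the family.

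The pair $(\Lambda(u\setminus\{i\}),\Lambda(u\cup\{i\}))$ has the law of $(\lambda(s),\lambda(s+1))$ for some $s<M$. By the Burkholder--Davis--Gundy inequality, the corresponding increment of $h_f$ has fourth moment $O(M^{2k-2})$. Jensen's inequality then gives
$$
\E\,{\rm Inf}_i(\bar G_f)^2\le\E\,{\rm Inf}_i(G_f)^2=O_\delta(M^{-2}).
$$
Apply (\ref{inv}) conditionally on the family. The expectation of its right side is $O_\delta(M^{-1/2})$. So (\ref{law}) also holds with $\gamma$ in place of $\chi$, and we may choose a single sequence $(\delta_n,M_n)$ along which it does.

Define $\Phi_n$ linearly by $\Phi_nh_f=\bar G_f(\gamma)$ for homogeneous $f$. A multilinear form of degree $k$ in independent Gaussians lies in the $k$th chaos. So condition (i) of Proposition \ref{chaos} holds for every realisation of the family. By (\ref{law}), $(\Phi_ng)_g\to(g(\lambda(1)))_g$ in law, and hence $\Phi_n(fg)-\Phi_nf\,\Phi_ng\to0$ in probability. By (\ref{lev}) we may also arrange that $\E(\Phi_nf)^2$ is bounded for each $f$.

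It remains to fix the family. Take a basis $f_1,f_2,\dots$ of $\cS$ and put $b_j=\sup_n\E(\Phi_nf_j)^2$. With probability at least $\frac12$ over the family, $\E_\gamma(\Phi_nf_j)^2\le2^{j+1}b_j$ for all $j$. Moreover
$$
\sum_{i,j}2^{-i-j}\,\E_\gamma\min\big(1,|\Phi_n(f_if_j)-\Phi_nf_i\,\Phi_nf_j|\big)
$$
tends to zero in probability. We can therefore choose one realisation for each $n$ so that (ii) holds. Propositions \ref{chaos} and \ref{jordan} complete the proof. \done

\subsection{The threefold way}
Our main result now follows by combining Propositions \ref{blow}, \ref{family} and \ref{gauss}.

\begin{theorem}\label{main}
Let $\beta>0$ and $r\ge2$. If a Dyson limit of $r$-clusters is also a resampling limit, then $\beta\in\cB_r$.
\end{theorem}

Each value in $\cB_r$ does occur. To see this, note first that finitely many independent Ornstein--Uhlenbeck processes, with arbitrary rates, can be approximated by resampling. Write each Gaussian coordinate as a sum of $n$ independent identically distributed Gaussians, and resample these at its rate $c$. Given which summands are resampled, the old and new values are jointly Gaussian, and their correlation tends to $e^{-ct}$ as $n\to\infty$. The two-time laws thus converge in total variation, and so do those of any measurable function of the coordinates. Now take the Ornstein--Uhlenbeck process on the simple Jordan algebra of rank $r$ and Peirce constant $\beta$. The radial part of its Laplacian is $D$ \cite{FK94}, so its eigenvalues obey (\ref{dbm}) with $N=r$ and $U$ quadratic.

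\begin{theorem}\label{airy}
Let $\mathcal A_1(t)\ge\mathcal A_2(t)\ge\cdots$ be the Airy$_\beta$ line ensemble, normalised to have unit diffusivity, and let $r\ge4$. The following are equivalent.

\smallskip\noindent
{\rm(a)} There are $\R^r$-valued measurable functions $F_n$ of independent random variables, and resampling rates, such that for each rational $t\ge0$
$$
\big(F_n(\xi),F_n(\xi^t)\big)\to\big((\mathcal A_i(0))_{i\le r},(\mathcal A_i(t))_{i\le r}\big)\quad\text{in law}.
$$
{\rm(b)} $\beta\in\{1,2,4\}$.
\end{theorem}

\pf Assume (a). By \cite{GXZ24,HZ24} the top $r$ lines, minus their mean, form a Dyson limit. It is not degenerate, since the lines are distinct at a fixed time. Ordering the coordinates of $F_n$ and subtracting their mean shows that it is a resampling limit, so (b) follows from Theorem \ref{main}.

For $\beta=1,2,4$ and quadratic $U$, the process (\ref{dbm}) is the spectrum of a matrix of independent Ornstein--Uhlenbeck processes \cite{Dy62a}. The approximation just described and a diagonal argument give (a). \done

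The obstruction is uniform over the edge, the bulk and all system sizes. Call a cluster normalised if Brownian scaling has been used to make the median of $|y(0)|$ equal to one.

\begin{corollary}
For each $\beta\notin\{1,2,4\}$ there are $\eta>0$ and a finite set of times with the following property. For every normalised $4$-cluster, whatever $N$, $U$ and its position, and for every resampling model, the two-time laws are at Prokhorov distance at least $\eta$ at one of these times.
\end{corollary}

\pf Suppose not. Enumerate the non-negative rationals. For each $n$ there are then a normalised cluster and a resampling model which agree to within $1/n$ at the first $n$ of these times. By (\ref{lc}) and the normalisation, the scales $R_n$ lie between positive constants and the clusters are tight. A subsequ␣ential limit is both a Dyson limit and a resampling limit, contrary to Theorem \ref{main}. \done

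For example, when $\beta\notin\{1,2,4\}$ there is no choice of rates for resampling the independent entries of the bidiagonal model that produces Dyson dynamics at the soft edge, even though its one-time law is correct. Theorem \ref{main} also shows that the two-time laws of the top gap alone force $\beta$ to be an integer. Our argument uses at least two lines, and it leaves open whether the law of the single process $\mathcal A_1$ already forces $\beta\in\{1,2,4\}$.

\end{document}
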